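\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\emph{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ulam's problem for MLQs]{Ulam's problem for multiline queues and the multispecies TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiline queues with spectral parameters define a random permutation of $n$, which is the steady state of the multispecies TASEP on a ring when the parameters are equal.
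We prove that its longest increasing and decreasing subsequences have lengths asymptotic to constant multiples of $n^{2/3}$ and $n^{1/3}$, and we give a variational formula for the dependence on the parameters.
For the TASEP, we show that these subsequences converge to an explicit cubic curve and an explicit cosine curve, respectively.
\end{abstract}

\maketitle
\tableofcontents

%=====================================================================
\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) is a basic example of a particle system out of equilibrium.
In its version with $n$ species on a ring of $n$ sites, a state is a permutation $w=w_1\dotsm w_n$, and each cyclically adjacent pair with $w_i>w_{i+1}$ is exchanged at rate $1$.
Ferrari and Martin~\cite{FM07}, extending work of Angel~\cite{Angel06}, constructed the steady state from multiline queues (MLQs).
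Their construction has led to
\begin{itemize}
\item exact formulas for special states and for correlations~\cite{AasLin,AyLin},
\item the limiting direction of a random walk on the affine symmetric group~\cite{Lam15,AyLin},
\item a description of the process on $\ZZ$, where particles gather into convoys~\cite{AAV}, and
\item a scaling limit of the latter, the stationary horizon~\cite{BSS}.
\end{itemize}
Aas, Grinberg, and Scrimshaw~\cite{AGS} attached a spectral parameter to each site, and proved that the resulting weights do not depend on the order of the lines of the MLQ.
After normalization, these weights form the steady state of an inhomogeneous PushTASEP~\cite{AM}.

These results describe particular states, or a small part of a typical state.
A classical test of our understanding of a random permutation as a whole is Ulam's problem, which asks for its longest monotone subsequences.
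For the uniform measure, their length is asymptotic to $2\sqrt n$~\cite{Ham72,LS77,VK77}, and they follow the diagonals of the square.
Solutions are also known for permutations sampled from a density~\cite{DZ95} and for the Mallows measure~\cite{MS13,BP15}.
We are not aware of an earlier result for the steady state of the TASEP.

In this paper, we solve Ulam's problem to leading order for the measures of~\cite{AGS} whose parameters vary continuously around the ring (Theorem~\ref{thm:main}).
For the TASEP, the points $(i/n,w_i/n)$ fill the unit square uniformly, but the answer differs from the uniform one in every respect.
There are universal constants $\gamma_{2/3},\gamma_{1/3}\in(0,\infty)$ such that the longest increasing and decreasing subsequences have lengths asymptotic to
\[
\gamma_{2/3}\,6^{-1/3}\,n^{2/3}
\qquad\text{and}\qquad
\gamma_{1/3}\,\pi^{2/3}\,n^{1/3}.
\]
In the coordinates $(\xi,y)=(i/n,w_i/n)$, these subsequences converge to the curves
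\[
\xi=3y^2-2y^3
\qquad\text{and}\qquad
y=\cos^2(\pi\xi/2).
\]
We characterize the two constants as growth rates in the stationary horizon, but we do not evaluate them.

The scheme of the proof comes from Hammersley~\cite{Ham72} and Deuschel and Zeitouni~\cite{DZ95}: subadditivity gives a local answer, which is then optimized over curves.
The difficulty is that the points are strongly dependent, while an upper bound must hold along exponentially many paths at once.
For increasing subsequences, we obtain independence along each path by reordering the lines as in~\cite{AGS}.
This is a counterpart of the independence property of Busemann functions studied by Shen~\cite{Shen}.
For decreasing subsequences, we trace the particles back through the MLQ, using the interlacing that underlies the determinant formula of~\cite[\S5]{AGS}.
We also need an estimate for three lines (Lemma~\ref{lem:triple}), which controls decreasing pairs at all scales down to consecutive labels.
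The convergence of particle counts in Lemma~\ref{lem:local} adapts the finite-dimensional part of~\cite{BSS} to the ring.

Section~\ref{sec:background} contains the definitions and basic estimates.
We state our results in Section~\ref{sec:results} and specialize them to the TASEP in Section~\ref{sec:tasep}.
Sections~\ref{sec:steps} and~\ref{sec:main} contain the proofs of Theorems~\ref{thm:steps} and~\ref{thm:main}, and Section~\ref{sec:remarks} collects some remarks.

%=====================================================================
\section{Background and definitions}
\label{sec:background}

Fix a continuous function $f\colon\RR/\ZZ\to(0,\infty)$, and take the spectral parameters to be $x_i=f(i/n)$.
\defn{Sites} are elements of $\ZZ/n\ZZ$.
We extend sets of sites and words periodically to $\ZZ$, and write $B(I)=|B\cap I|$ for an interval $I\subseteq\ZZ$.
Put
\[
\ell=n^{2/3},\qquad k^*=\min(k,n-k).
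\]
The letters $c,C$ denote positive constants, depending only on $\max f/\min f$ unless we say otherwise, and $a\asymp b$ means $cb\le a\le Cb$.
We write \defn{whp} for ``with probability tending to $1$ as $n\to\infty$'', and we omit integer parts of lengths that tend to infinity.

\subsection{Queues}

A \defn{$k$-queue} is a set of $k$ sites.
Let $B,S$ be queues with $|B|<|S|$.
Place a customer at each site of $B$, and \defn{serve} the customers one at a time by moving each to the first free site of $S$ weakly to its right.
Let $D(B,S)$ be the set of sites taken.
The other sites of $S$ are \defn{unused} for $(B,S)$.
The following standard description shows that the order of service does not affect these sets.

\begin{lemma}
\label{lem:record}
A site $z$ is unused if and only if $S(y,z]>B(y,z]$ for all $y<z$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a walk with $\varphi(z)-\varphi(y)=S(y,z]-B(y,z]$.
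No customer passes or stops at an unused site $z$.
So for $z-n\le y<z$, the customers from $(y,z]$ are served in $(y,z)$, which gives the inequality.
It extends to all $y<z$ by periodicity.
Thus each unused site is a strict record of $\varphi$.
Since $\varphi$ has steps $0,\pm1$ and gains $|S|-|B|$ per period, it has $|S|-|B|$ strict records per period.
This is also the number of unused sites.
\end{proof}

In particular, the number of unused sites in $(z,z']$ is
\begin{equation}
\label{eq:max}
\max_{y\le z'}\varphi(y)-\max_{y\le z}\varphi(y).
\end{equation}
When $|B|>|S|$, we define $D(B,S)$ by the \defn{mirror rule}: its complement is obtained by serving the complement of $B$ in the complement of $S$, moving to the left.

\subsection{Multiline queues}

\begin{dfn}
An \defn{MLQ} is a sequence of queues $q_0,\dots,q_R$, called \defn{lines}, of sizes $k_0<\dots<k_R$.
The sites of $q_0$ hold customers of \defn{class} $0$.
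For $l=1,\dots,R$, the customers of line $l-1$ are served by $q_l$ in order of increasing class, and a customer of class $l$ is \defn{born} at each unused site.
\end{dfn}

Ties are broken by any fixed rule.
The customers of class at most $j$ occupy in line $l$ the set $A_j^l$ given by $A_j^j=q_j$ and $A_j^l=D(A_j^{l-1},q_l)$.
We write $A_j=A_j^R$.
The births of class $l$ are the unused sites for $(q_{l-1},q_l)$.

\begin{example}
Let $n=4$, with lines $\emptyset$, $\{2\}$, $\{1,4\}$, $\{1,2,3\}$, $\{1,2,3,4\}$.
The customer of class $1$ visits the sites $2,4,1,1$, and the customer of class $2$ visits $1,2,2$.
The classes in the last line form the word $1234$.
\end{example}

Given the position in $\ZZ$ of a customer in the last line, we lift its earlier positions to $\ZZ$ by following it backwards.

\begin{lemma}
\label{lem:order}
Suppose that two customers of classes $a>a'$ have positions $z<z'$ in line $l$.
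Then the second customer has a position greater than $z$ in line $l-1$.
Consequently:
\begin{enumerate}
\item[(a)] the two customers are in the same order in every earlier line containing both;
\item[(b)] if customers of classes $R,R-1,\dots,1$ stand in this order in an interval $J$ of the last line, then their births lie in $J$, in the same order.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise the second customer passes $z$, which is still free when that customer is served.
Customers never move left, so (a) follows.
For (b), apply (a), and then the first assertion with $a=l$ and $a'=l-1$.
\end{proof}

\subsection{Random queues}

A \defn{random $k$-queue} is a $k$-queue $q$ chosen with probability proportional to $\prod_{i\in q}x_i$.
Take independent random queues of sizes $0,1,\dots,n$, and let $w_i$ be the class at site $i$ in the last line.
We call $w_i$ a \defn{label}.
The probability of the permutation $w$ is its spectral weight from~\cite{AGS}, divided by $\prod_{k=1}^{n-1}e_k(x_1,\dots,x_n)$.

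The sets $A_j$ make sense for any ordering of the lines: start from the line of size $k_j$, and apply $D(\,\cdot\,,q)$ for each later line $q$ in turn.
We use the following form of~\cite[Thms.~3.1 and~3.5]{AGS}.
The case of equal parameters goes back to~\cite{FM07,AAMP}.

\begin{thm}[\cite{AGS}]
\label{thm:AGS}
For independent random queues of sizes $k_0<\dots<k_R$, arranged in any order, $(A_j)_j$ has the same law as $\bigl(\{i\mid w_i\le k_j\}\bigr)_j$.
\end{thm}

In particular, every intermediate set of size $k$ in the construction is a random $k$-queue.

For real $0<k<n$, define $s_k$ and $p_i(k)$ by
\[
p_i(k)=\frac{x_ie^{s_k}}{1+x_ie^{s_k}},\qquad \sum_{i=1}^n p_i(k)=k.
\]
A \defn{Bernoulli $k$-queue} contains each site $i$ independently with probability $p_i(k)$.
Conditioned on having size $k'$, it is a random $k'$-queue.
The derivatives $\partial p_i/\partial s_k=p_i(1-p_i)$ at different sites are comparable, so
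\begin{equation}
\label{eq:p}
\frac{\partial p_i(k)}{\partial k}\asymp\frac1n,\qquad p_i(k)\bigl(1-p_i(k)\bigr)\asymp\frac{k^*}{n}.
\end{equation}

\begin{lemma}
\label{lem:density}
On any set of at most $3n/4$ sites, the law of a random $k$-queue has density at most $C$ with respect to that of a Bernoulli $k$-queue.
On a set of $o(n)$ sites, the two laws are at total variation distance $o(1)$ if $k^*\asymp n$.
\end{lemma}

\begin{proof}
At a configuration with $j$ elements, the density is the probability that the Bernoulli queue has $k-j$ elements on the other sites, divided by the probability that it has size $k$.
By~\eqref{eq:p} and the standard local bounds for sums of independent indicators, the numerator is at most $C/\sqrt{k^*}$.
The denominator is at least $c/\sqrt{k^*}$, because an integer mean of such a sum is a mode.
The second claim follows from the local limit theorem.
\end{proof}

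\begin{lemma}
\label{lem:busy}
Let $B,S$ be random queues with $|S|-|B|\ge\Delta n$, and let $J$ be an interval of length $T$.
The probability that some interval $I$ meeting $J$ has $|I|\ge T$ and $S(I)\le B(I)$ is at most $Ce^{-c\Delta^2T}$.
\end{lemma}

\begin{proof}
Consider the centered count $S(I)-\sum_{i\in I}p_i(|S|)$, and likewise for $B$.
By Lemma~\ref{lem:density} and Hoeffding's maximal inequality, its absolute value reaches $a$ on some subinterval of a given interval of length $t$ with probability at most $Ce^{-ca^2/t}$.
(For $t>3n/4$, use that it vanishes on a full period, and cover a period by two arcs.)
If $2^jT\le|I|<2^{j+1}T$, then $I$ lies in a fixed interval of length $5\cdot2^jT$.
By~\eqref{eq:p}, the inequality $S(I)\le B(I)$ forces one of the centered counts to have absolute value at least $c\Delta2^jT$.
We may assume $\Delta^2T\ge1$, and we sum over $j\ge0$.
\end{proof}

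\begin{lemma}
\label{lem:delay}
Let $q_0,\dots,q_M$ be an MLQ of independent random queues with $k_l-k_0\ge l\Delta n$, and let $J$ be an interval of length $T$.
Outside an event that is determined by the lines and has probability at most $Ce^{-c\Delta^2T}$, every customer of class $0$ starting in $J$ moves a total distance less than $T$, however ties are broken.
\end{lemma}

\begin{proof}
Put $T_l=T/(3l^{3/2})$, so that $\sum_lT_l<T$.
If a customer moves at least $T$, consider the first $l$ at which it moves from $y$ to $z\ge y+T_l$.
Then $y$ lies in a fixed interval of length $2T$.
Let $z_0<y$ be the last unused site before $y$ for $(A_0^{l-1},q_l)$.
There is no unused site in $(z_0,z]$, so~\eqref{eq:max} gives $q_l(I)\le A_0^{l-1}(I)$ for $I=(z_0,z)$.
This interval contains $y$ and has length at least $T_l$.
Cover the possible values of $y$ by $Cl^{3/2}$ intervals of length $\lceil T_l\rceil$.
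By Lemma~\ref{lem:busy}, the probability that such an $I$ exists for some $l$ is at most $\sum_l Cl^{3/2}e^{-cl^{1/2}\Delta^2T}$.
This is at most $Ce^{-c\Delta^2T}$ when $\Delta^2T\ge1$, and the other case is trivial.
\end{proof}

%=====================================================================
\section{Main results}
\label{sec:results}

\subsection{A variational formula}

We index the two directions by their exponents: $\alpha=2/3$ stands for increasing, and $\alpha=1/3$ for decreasing.
For a rectangle $Q\subseteq[0,1]^2$, let $L_\alpha(Q)$ be the greatest length of a subsequence of $w$ of the corresponding direction whose points $(i/n,w_i/n)$ lie in $Q$.
Write $L_\alpha=L_\alpha([0,1]^2)$.
Define
\[
\rho(\xi,s)=\frac{f(\xi)e^s}{1+f(\xi)e^s},\qquad
\chi=\rho(1-\rho),\qquad
y(s)=\int_0^1\rho(\xi,s)\,d\xi .
\]
Let $y\mapsto s(y)$ be the inverse of the last function, so that $s_k\to s(y)$ when $k/n\to y\in(0,1)$.
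Put
\[
V_\alpha(Q)=\sup\int\bigl(\chi(\xi,s)\,\dot\xi\bigr)^{\alpha}\,|\dot s|^{1-\alpha}\,dt .
\]
The supremum is over piecewise linear curves $(\xi(t),s(t))$ with $(\xi,y(s))\in Q$ and $\dot\xi\ge0$, where we require $\dot s\ge0$ if $\alpha=2/3$ and $\dot s\le0$ if $\alpha=1/3$.
It is finite by H\"older's inequality, because $\chi$ decays exponentially in $|s|$.

\begin{thm}
\label{thm:main}
There are constants $\gamma_{2/3},\gamma_{1/3}\in(0,\infty)$, independent of $f$, such that for every rectangle $Q\subseteq[0,1]^2$ and both values of $\alpha$,
\[
n^{-\alpha}L_\alpha(Q)\longrightarrow\gamma_\alpha V_\alpha(Q)
\qquad\text{in probability.}
\]
\end{thm}

The proof is in Section~\ref{sec:main}.

\begin{cor}
There is a constant $c>0$ such that whp the Robinson--Schensted shape of $w$ contains a rectangle with $cn^{1/3}$ rows and $cn^{2/3}$ columns, and is contained in one with $n^{1/3}/c$ rows and $n^{2/3}/c$ columns.
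\end{cor}

\begin{proof}
By Schensted's theorem, the shape $\lambda$ has $L_{1/3}$ rows and $L_{2/3}$ columns.
Hence $n\le jL_{2/3}+\lambda_{j}L_{1/3}$ for every $j$, and we take $j=cn^{1/3}$.
\end{proof}

\subsection{Steps of decreasing subsequences}

Our second result shows that a decreasing subsequence gains little from extreme labels, or from labels that are close together.

A \defn{step} of a decreasing subsequence is a pair of consecutive labels $a>a'$ in it.
The \defn{pivot} $\kappa$ of the step is the integer in $[a',a-1]$ divisible by the highest power of $2$, and that power $m$ is its \defn{order}.
Thus
\begin{equation}
\label{eq:pivot}
\kappa-m<a'\le\kappa<a\le\kappa+m ,
\end{equation}
and different steps have different pivots.

\begin{thm}
\label{thm:steps}
There is a constant $C$ such that for each $\delta\in(0,1]$, whp every decreasing subsequence of $w$ has
\begin{enumerate}
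\item[(a)] at most $C\delta^{1/3}n^{1/3}$ terms with $w_i^*\le\delta n$, and
\item[(b)] at most $C\delta^{1/2}n^{1/3}$ steps of order at most $\delta\ell$.
\end{enumerate}
\end{thm}

We prove this in Section~\ref{sec:steps}.

%=====================================================================
\section{The TASEP connection}
\label{sec:tasep}

For $f=1$, the permutation $w$ is the steady state of the TASEP~\cite{FM07}.
For general $f$, it is the steady state of the multispecies PushTASEP with rate $1/x_i$ at site $i$, up to reflection and the numbering of the species~\cite[Thm.~17]{AM}.

Suppose that $f=1$.
Then $\rho=y$ and $ds=dy/(y(1-y))$.
If $Q$ has width $W$ and vertical side $[y_0,y_1]$, then H\"older's inequality, together with its equality case, gives
\begin{equation}
\label{eq:V}
\begin{aligned}
V_{2/3}(Q)&=W^{2/3}\Bigl(\int_{y_0}^{y_1}y(1-y)\,dy\Bigr)^{1/3},\\
V_{1/3}(Q)&=W^{1/3}\Bigl(\int_{y_0}^{y_1}\frac{dy}{\sqrt{y(1-y)}}\Bigr)^{2/3}.
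\end{aligned}
\end{equation}
The integrals over $[0,1]$ are $1/6$ and $\pi$.
Put
\[
\Phi_{2/3}(y)=3y^2-2y^3,\qquad \Phi_{1/3}(y)=\frac2\pi\arccos\sqrt y .
\]

\begin{cor}
\label{cor:tasep}
For the steady state of the TASEP, we have
\[
n^{-2/3}L_{2/3}\to 6^{-1/3}\gamma_{2/3},\qquad n^{-1/3}L_{1/3}\to\pi^{2/3}\gamma_{1/3}
\]
in probability.
For each $\eps>0$, whp every longest subsequence of direction $\alpha$, at sites $i_1<\dots<i_L$, satisfies
\[
\Bigl|\frac{i_j}{n}-\frac jL\Bigr|+\Bigl|\Phi_\alpha\Bigl(\frac{w_{i_j}}n\Bigr)-\frac jL\Bigr|<\eps
\qquad\text{for all }j.
\]
\end{cor}

\begin{proof}
The limits follow from Theorem~\ref{thm:main} and~\eqref{eq:V}.
The convergence in that theorem is uniform in $Q$, because $L_\alpha(Q)$ is monotone and~\eqref{eq:V} is continuous.
Let the $j$-th term lie at $(\xi,y)$, and put $\Phi=\Phi_\alpha(y)$.
The rectangles that contain the earlier and the later terms give
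\[
j/L\le\xi^\alpha\Phi^{1-\alpha}+o(1),\qquad
1-j/L\le(1-\xi)^\alpha(1-\Phi)^{1-\alpha}+o(1).
\]
By the weighted AM--GM inequality, the two main terms have sum at most $1$, with equality only if $\xi=\Phi$.
By compactness, $\xi-\Phi=o(1)$, and then $j/L=\xi+o(1)$.
\end{proof}

%=====================================================================
\section{Proof of Theorem~\ref{thm:steps}}
\label{sec:steps}

By Lemma~\ref{lem:order}, a decreasing pair forces nearby births in two consecutive lines.
We bound the probability of this by comparison with non-colliding walks.

\subsection{Three lines}

\begin{lemma}
\label{lem:walks}
Let three independent walks start at $0,a,2a$, where $a\ge1$ is an integer.
Suppose that the $t$-th step of each is $1$ with probability $p_t$ and $0$ otherwise.
The probability that no two meet up to time $T$ is at most $Ca^3\tau^{-3/2}$, where $\tau=\sum_{t\le T}p_t(1-p_t)$.
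\end{lemma}

\begin{proof}
Let $P_{ij}$ be the probability that walks $i$ and $j$ do not meet up to time $T$.
The required probability is $P_{12}+P_{23}-P_{13}$, a case of the Pfaffian formula of~\cite{Ste90}.
Indeed, the corresponding combination of indicators equals $1$ if there is no meeting.
At a first meeting, two adjacent walks coincide, so one term vanishes and the other two cancel in conditional expectation.

Let $Z$ be the difference of the total displacements of two of the walks.
By the reflection principle, $P_{12}=P_{23}=\PP(-a<Z\le a)$ and $P_{13}=\PP(-2a<Z\le2a)$.
For $|\theta|\le\pi$, the characteristic function
\[
\EE e^{i\theta Z}=\prod_{t\le T}\bigl(1-2p_t(1-p_t)(1-\cos\theta)\bigr)
\]
lies in $[0,e^{-c\tau\theta^2}]$.
Fourier inversion gives $0\le\PP(Z=0)-\PP(Z=j)\le Cj^2\tau^{-3/2}$.
When we sum over $j$, the terms $\PP(Z=0)$ cancel, and the claim follows.
\end{proof}

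\begin{lemma}
\label{lem:triple}
Let $1\le m\le k^*/4$, and let $B_-,B,B_+$ be independent random queues of sizes $k-m,k,k+m$.
Let $J$ be an interval of length $b$, and put
\[
\beta=\max(1,bk^*/n),\qquad u=(\beta+m\sqrt\beta)/k^*.
\]
The probability that $J$ contains unused sites for both $(B_-,B)$ and $(B,B_+)$ is at most $Cu^{5/2}$.
\end{lemma}

\begin{proof}
We may assume that $J=(0,b]$ and $u\le1/4$, so that $b\le n/4$.
Put
\[
T=\Bigl\lfloor\frac n4\min\Bigl(1,\frac{k^*}{m^2}\Bigr)\Bigr\rfloor,
\qquad
\tau=\frac{Tk^*}{n}\asymp\min\Bigl(k^*,\frac{(k^*)^2}{m^2}\Bigr).
\]
Let $a-1$ be the largest difference between the counts of two of the three queues on a subinterval of $J$.

Suppose that $z\in J$ is unused for one of the pairs $(B',B'')$, with associated walk $\varphi$.
For $0\le t\le T$, Lemma~\ref{lem:record} gives $\varphi(-t)<\varphi(z)$ and $\varphi(b+t)-m=\varphi(b+t-n)<\varphi(z)$.
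Hence
\[
B''(-t,0]-B'(-t,0]>-a,\qquad B''(b,b+t]-B'(b,b+t]<a+m.
\]
Let $E$ be the event that these inequalities hold for both pairs and all such $t$.
It says that three walks to the left of $J$, started at spacing $a$, do not meet up to time $T$, and that the same is true of three walks to the right of $J$ started at spacing $a+m$.

First let $\PP_0$ be the law of three independent Bernoulli $k$-queues.
Then $a$ and the two systems of steps are independent, and $\EE_0a^6\le C\beta^3$ by the inequalities of Doob and Rosenthal.
Apply Lemma~\ref{lem:walks} on both sides if $m^2\le k^*$, and only on the left otherwise.
The resulting bounds are $C\beta^{3/2}(\sqrt\beta+m)^3\tau^{-3}$ and $C\beta^{3/2}\tau^{-3/2}$, respectively.
In both cases, $\PP_0(E)\le Cu^3$.

The event $E$ involves $b+2T\le3n/4$ sites.
By Lemma~\ref{lem:density}, we lose a constant factor on passing to Bernoulli queues with parameters $k-m,k,k+m$.
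By~\eqref{eq:p}, the density of their law on these sites with respect to $\PP_0$ has sixth moment at most
\[
\exp\Bigl(C(b+2T)\frac{m^2}{nk^*}\Bigr)\le\exp\bigl(C(u^2+1)\bigr).
\]
H\"older's inequality now gives $\PP(E)\le C\,\PP_0(E)^{5/6}\le Cu^{5/2}$.
\end{proof}

A \defn{box} is the product of an interval of sites and an interval of labels.
Its \defn{points} are the pairs $(i,w_i)$ that it contains.

\begin{cor}
\label{cor:pair}
Fix $\eps,X,Y>0$.
A box with $X\ell$ sites and $Y\ell$ labels, all in $[\eps n,(1-\eps)n]$, contains a decreasing pair of points with probability at most $C_\eps(XY^2)^{5/4}+o(1)$, uniformly in its position.
\end{cor}

\begin{proof}
Define pivots and orders by counting labels from the bottom of the box.
Then each order $m$ is at most $Y\ell$ and belongs to at most $Y\ell/m$ pivots.
For a given pivot $\kappa$, use Theorem~\ref{thm:AGS} with the sizes $\kappa-m,\kappa,\kappa+m$.
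By~\eqref{eq:pivot} and Lemma~\ref{lem:order}(b), a decreasing pair with this pivot produces the event of Lemma~\ref{lem:triple}.
The total probability is therefore at most
\[
C_\eps\sum_{m}\frac{Y\ell}{m}\Bigl(Xn^{-1/3}+\frac{m\sqrt X}{\ell}\Bigr)^{5/2}
\le C_\eps\bigl(X^{5/2}Yn^{-1/6}+X^{5/4}Y^{5/2}\bigr),
\]
where $m$ runs over the powers of $2$ up to $Y\ell$.
\end{proof}

\subsection{Counting steps}

\begin{proof}[Proof of Theorem~\ref{thm:steps}]
Fix powers of two $k\le n$ and $m\le k/4$.
There are at most $2k/m$ pivots of order $m$ with $k\le\kappa^*<2k$.
For a large constant $C_0$, put
\[
r=\bigl\lceil C_0\bigl((k/m)^{2/7}+m^{2/3}k^{-1/9}\bigr)+\log^2n\bigr\rceil .
\]
We claim that, with probability at least $1-e^{-r}$, no decreasing subsequence has $2r$ steps with such pivots.
We may assume $r\le k/m$.

Given $2r$ such steps, keep every second pivot, obtaining $\kappa_1>\dots>\kappa_r$.
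There are at most $(Ck/(mr))^r$ choices for this sequence.
For a fixed choice, use Theorem~\ref{thm:AGS} with the $3r$ sizes $\kappa_i-m,\kappa_i,\kappa_i+m$.
By~\eqref{eq:pivot}, each of the classes $1,\dots,3r-1$ contains a term of the subsequence; the classes between two triples contain the discarded steps.
Choose one term in each class.
By Lemma~\ref{lem:order}(b), their births form an increasing sequence in $(0,n]$.

Divide $(0,n]$ into $r$ intervals of length at most $\lceil n/r\rceil$.
For each $i$, record which intervals contain the two births in the classes adjacent to $\kappa_i$.
This gives a weakly increasing sequence of length $2r$, for which there are at most $8^r$ choices.
The two births for $\kappa_i$ lie in a specified union of $h_i$ consecutive intervals.
Here $\sum h_i\le2r$, so $\prod h_i\le2^r$.
These births are unused sites for the $i$-th triple of lines, and different triples are independent.
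Lemma~\ref{lem:triple} applies to the $i$-th triple with $u\le Ch_i(1/r+m/\sqrt{kr})$.
Altogether, the probability in question is at most
\[
\biggl(\frac{Ck}{mr}\Bigl(\frac1r+\frac{m}{\sqrt{kr}}\Bigr)^{5/2}\biggr)^r\le e^{-r}
\]
if $C_0$ is large.
This proves the claim, and whp its conclusion holds for all $k$ and $m$ at once.

Only $Ck^{1/3}$ pivots with $k\le\kappa^*<2k$ have order greater than $k^{2/3}/4$.
Summing the claim over the smaller orders, we see that any decreasing subsequence has at most
\begin{equation}
\label{eq:allsteps}
C(k^{1/3}+\log^3n)
\end{equation}
steps with $k\le\kappa^*<2k$.
The sum of~\eqref{eq:allsteps} over $k\le\delta n$ gives (a).
For (b), use~\eqref{eq:allsteps} when $k\le\delta^{3/2}n$.
For larger $k$, summing the claim over $m\le\delta\ell$ gives the bound
\[
C\bigl(k^{2/7}+(\delta\ell)^{2/3}k^{-1/9}+\log^3n\bigr).
\]
Each of the two ranges of $k$ contributes at most $C\delta^{1/2}n^{1/3}+o(n^{1/3})$.
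\end{proof}

%=====================================================================
\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

For a box $\Gamma$, let $\widehat L_\alpha(\Gamma)$ be $n^{1/3-\alpha}$ times the greatest length of a subsequence of direction $\alpha$ among its points.

\subsection{The local limit}

Let $F_0,\dots,F_R$ be independent two-sided standard Brownian motions with drifts $\theta_0<\dots<\theta_R$.
Starting from $g=F_j$, replace $g$ for $l=j+1,\dots,R$ in turn by
\begin{equation}
\label{eq:brownian}
t\longmapsto F_l(t)-\sup_{t'\le t}\bigl(F_l(t')-g(t')\bigr),
\end{equation}
and call the result $G_j$.
For a rectangle $\Pi=(t,t']\times(\theta_i,\theta_j]$, let $\mu(\Pi)$ be the increment of $G_j-G_i$ over $(t,t']$.
Up to normalization and reflection, the $G_j$ are the marginals of the stationary horizon~\cite{Bus,BSS}.

Fix $\xi\in\RR/\ZZ$ and $y\in(0,1)$, and put $\chi=\chi(\xi,s(y))$.
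Choose $i_n,k_n$ with $i_n/n\to\xi$ and $k_n/n\to y$.
Give the pair $(i,k)$ the local coordinates
\[
\bigl(\chi(i-i_n)/\ell,\ n^{1/3}(s_k-s_{k_n})\bigr).
\]
We write $\Gamma_n\to\Pi$ if the corners of the boxes $\Gamma_n$ converge to those of $\Pi$ in these coordinates.

\begin{lemma}
\label{lem:local}
There are finite random variables $\Lambda_\alpha(\Pi)$, determined by $\mu$, such that $\widehat L_\alpha(\Gamma_n)$ converges in law to $\Lambda_\alpha(\Pi)$ whenever $\Gamma_n\to\Pi$.
The convergence holds jointly for finitely many rectangles.
\end{lemma}

\begin{proof}
We first treat the numbers of points.
Use Theorem~\ref{thm:AGS} with sizes whose local coordinates tend to $\theta_0,\dots,\theta_R$.
From the counting function of each line, subtract the partial sums of $p_i(k_n)$, and divide by $n^{1/3}$.
By Lemma~\ref{lem:density} and Donsker's theorem, these functions converge locally uniformly in law to $F_0,\dots,F_R$.

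By~\eqref{eq:max}, the map $D$ acts on counting functions as in~\eqref{eq:brownian}, up to an additive constant.
At each stage, its inputs are random queues whose densities differ by at least a constant times $n^{-1/3}$.
So Lemma~\ref{lem:busy} shows that the supremum is attained at a tight distance in local coordinates.
By induction, each stage converges, and its limit is a Brownian motion with drift.
Hence $n^{-1/3}$ times the number of points in $\Gamma_n$ converges to $\mu(\Pi)$, jointly in the rectangles.
This also shows that the laws defining $\mu$ are consistent as the set of drifts varies.

For a single box, we may use just two lines.
The number of points is then the positive part of $\max_{z<y\le z'}\varphi(y)-\max_{y\le z}\varphi(y)$.
The rescaled limit of this difference has no atom at $0$.
So the probability that $\Gamma_n$ is empty tends to $\PP(\mu(\Pi)=0)$.
It follows that the indicators of nonempty boxes converge jointly with the numbers of points.

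Now divide $\Pi$ into a $2^d\times2^d$ grid of cells.
A \defn{path} is a sequence of cells in which each is the right or upper neighbor of the previous one.
Let $\Lambda^d_{2/3}$ be the largest $\mu$-mass of a path.
Let $\Lambda^d_{1/3}$ be the largest number of cells of positive mass such that each is strictly to the right of and strictly below the previous one.
We have shown that the corresponding quantities for $\Gamma_n$ converge to these, jointly in $d$.

The discrete quantities equal $\widehat L_\alpha(\Gamma_n)$ unless some row or column of the grid contains a decreasing pair.
By Corollary~\ref{cor:pair}, this has probability at most
\[
C_{\Pi,y}\bigl(2^d2^{-5d/2}+2^d2^{-5d/4}\bigr)+o(1).
\]
Thus $\PP(\Lambda_\alpha^d\ne\Lambda_\alpha^{d+1})=O(2^{-d/4})$, and $\Lambda_\alpha^d$ is almost surely eventually constant.
Let $\Lambda_\alpha(\Pi)$ be its final value.
The same bound proves the stated convergence.
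\end{proof}

\begin{lemma}
\label{lem:kingman}
There are constants $\gamma_\alpha\in[0,\infty]$ such that, as $K\to\infty$,
\[
K^{-1}\Lambda_\alpha\bigl((0,KX]\times(0,KY]\bigr)\longrightarrow\gamma_\alpha X^\alpha Y^{1-\alpha}
\]
in probability, uniformly for $X,Y$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
The map~\eqref{eq:brownian} commutes with translations, with the addition of a common linear function, and with Brownian scaling.
Hence the law of $\mu$ is invariant under translations of the plane, and the map $(t,\theta)\mapsto(a^2t,\theta/a)$ multiplies it by $a$.
For finitely many drifts, $\mu$ is an equivariant function of Brownian increments.
So $\mu$ is mixing under horizontal translations.

By Lemma~\ref{lem:local}, $\Lambda_\alpha$ is monotone in the rectangle, and superadditive along the diagonal of direction $\alpha$.
Kingman's theorem shows that
\[
K^{-1}\Lambda_{2/3}\bigl((0,K]\times(0,K]\bigr)
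\qquad\text{and}\qquad
K^{-1}\Lambda_{1/3}\bigl((0,K]\times(-K,0]\bigr)
\]
converge almost surely along the integers, to limits in $[0,\infty]$ that are invariant under the respective diagonal shifts.
The square of side $K$, shifted right by $1$, contains the diagonally shifted square of side $K-1$.
So the horizontal shift does not decrease the limit.
It preserves the law of the limit, and hence preserves the limit itself.
By mixing, the limit is a constant $\gamma_\alpha$.
Monotonicity extends the convergence to real $K$.

Finally, put $t=X^{1/3}Y^{2/3}$.
By scaling, $\Lambda_\alpha$ of an $X\times Y$ rectangle has the law of $\Lambda_\alpha$ of a $t\times t$ square, multiplied by $\sqrt{X/t}$ when $\alpha=2/3$.
\end{proof}

Define the \defn{value} of a box $\Gamma$ with sites $(i,i+b]$ and labels $(k,k']$ by
\[
v_\alpha(\Gamma)=\bigl(\chi(i/n,s_k)\,b/\ell\bigr)^{\alpha}\bigl(n^{1/3}(s_{k'}-s_k)\bigr)^{1-\alpha}.
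\]
Fix $\eps>0$ and $H>1$.
Consider the boxes with both side lengths in $[K\ell/H,HK\ell]$ and with labels in $[n/H,n-n/H]$.
Every sequence of these has a subsequence to which Lemma~\ref{lem:local} applies.
Therefore, if $\gamma_\alpha<\infty$, then
\begin{equation}
\label{eq:boxLLN}
\lim_{K\to\infty}\limsup_{n\to\infty}\ \sup_\Gamma\
\PP\bigl(|\widehat L_\alpha(\Gamma)-\gamma_\alpha v_\alpha(\Gamma)|>\eps K\bigr)=0 .
\end{equation}
If $\gamma_\alpha=\infty$, then the lower bound in~\eqref{eq:boxLLN} holds with any finite constant in place of $\gamma_\alpha$.

The main step of the proof is the following statement.

\begin{prop}
\label{prop:rect}
The constants $\gamma_\alpha$ are finite.
Let $Q\subseteq[0,1]\times(0,1)$ be a closed rectangle of width $0<W\le1/3$, with vertical side $[y_0,y_1]$.
Put $\sigma=s(y_1)-s(y_0)>0$, and let $\chi_-\le\chi_+$ be the extreme values of $\chi(\xi,s(y))$ on $Q$.
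For every $\eps>0$, whp
\[
\gamma_\alpha(\chi_-W)^\alpha\sigma^{1-\alpha}-\eps
\le n^{-\alpha}L_\alpha(Q)
\le\gamma_\alpha(\chi_+W)^\alpha\sigma^{1-\alpha}+\eps .
\]
\end{prop}

\begin{proof}[Proof of the lower bound]
Place $N=\lfloor n^{1/3}/K\rfloor$ boxes along the diagonal of $Q$ of direction $\alpha$, with equal widths and equal increments of $s$.
Each has value at least $K(\chi_-W)^\alpha\sigma^{1-\alpha}-o(1)$.
By~\eqref{eq:boxLLN} and Markov's inequality, if $K$ is large, then with probability as close to $1$ as we wish, all but $\eps N$ of the boxes have $\widehat L_\alpha\ge\gamma_\alpha v_\alpha-\eps K$.
Concatenate their subsequences, and let $\eps\to0$.
\end{proof}

If $\gamma_\alpha$ were infinite, this argument would give $n^{-\alpha}L_\alpha\to\infty$.
For $\alpha=1/3$, that contradicts Theorem~\ref{thm:steps}(a).
For $\alpha=2/3$, it contradicts~\eqref{eq:strip} below.
So both constants are finite, and it remains to prove the two upper bounds.

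\subsection{Independence along increasing paths}

Fix $\delta>0$, put $R=\lceil n^{1/3}/\delta\rceil$, and let $J$ be an interval of $n/2$ sites.

\begin{lemma}
\label{lem:indep}
There are random sets $\emptyset=A_0\subseteq A_1\subseteq\dots\subseteq A_R=J$ with the following properties.
\begin{enumerate}
\item[(a)] They can be coupled with $w$ so that whp $A_j=\{i\in J\mid w_i\le k_j\}$ for all $j$, where the $k_j$ are random integers with $|k_j-jn/R|\le n/(4R)$.
\item[(b)] For $0<j<R$, the set $A_j$ is the restriction to $J$ of a Bernoulli $(jn/R)$-queue.
\item[(c)] For all $j$ and $z$, the families $(A_h\cap(-\infty,z])_{h\le j}$ and $(A_h\cap(z,\infty))_{h\ge j}$ are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n'$ be a multiple of $n$, and repeat the spectral parameters periodically on a ring of $n'$ sites.
The estimates of Section~\ref{sec:background} hold on this ring with the same constants.
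For $0<j<R$, let $q_j$ be independent Bernoulli $(jn'/R)$-queues.
With probability at least $1-2Re^{-n'/(8R^2)}$, all their sizes are within $n'/(4R)$ of the means.
Given such sizes, the lines form an MLQ of independent random queues, and we obtain sets $A_j$.
On the exceptional event, define these arbitrarily.
Let the required law be any limit point of the law of $(A_j\cap J)_j$ as $n'\to\infty$, with $n$ fixed.
Then (b) follows from Theorem~\ref{thm:AGS}.

For $n'=n$, that theorem gives the coupling in (a).
So it suffices to show that the laws on $J$ for $n$ and for $n'$ are at total variation distance $o(1)$, uniformly in $n'$.
When computing $D(A_j^{j+l-1},q_{j+l})$, \defn{truncate} the test of Lemma~\ref{lem:record} by checking only those $y$ with $z-y\le\lceil n/(12l^{3/2})\rceil$.
These distances add up to at most $n/4$.
Thus the truncated sets in $J$ depend only on the lines in a fixed interval of $3n/4$ sites, and their law does not depend on $n'$.
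By Lemma~\ref{lem:busy} with $\Delta=l/(2R)$, truncation changes the result in $J$ with probability at most $CnR^2e^{-cn/R^2}=o(1)$.
This proves (a).

For (c), use Theorem~\ref{thm:AGS} to arrange the lines in the order
\[
q_{R-1},q_{R-2},\dots,q_{j+1},\ q_1,q_2,\dots,q_j .
\]
For $h\le j$, the set $A_h$ is then computed using only the rule that moves customers to the right.
For $h\ge j$, it is computed using only the mirror rule.
Truncate every operation at distance $n'/(3R)$.
By Lemma~\ref{lem:busy}, this changes nothing with probability tending to $1$ as $n'\to\infty$.
After truncation, the two families in (c) depend on the lines in disjoint intervals, one on each side of $z$.
They are therefore independent, and this property passes to the limit.
\end{proof}

Say that the sites in $A_j\setminus A_{j-1}$ have class $j$.
A \defn{block} of size $X\times Y$ consists of $X\ell$ consecutive sites of $J$ and $Y/\delta$ consecutive classes.
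For a block $\Gamma$, let $Z(\Gamma)$ be $n^{-1/3}$ times the greatest length of a sequence of its sites, read from left to right, whose classes belong to $\Gamma$ and weakly increase.
Under the coupling, $Z$ bounds $\widehat L_{2/3}$ from above.
Call a family of blocks \defn{increasing} if each lies strictly to the right of and strictly above the previous one.
By Lemma~\ref{lem:indep}(c) and induction, the contents of the blocks of an increasing family are independent.

Every path in a grid of blocks splits into two increasing families.
The cells entered by a horizontal step, grouped by rows, form the \defn{horizontal family}.
The remaining cells, grouped by columns, form the \defn{vertical family}.

\begin{lemma}
\label{lem:moment}
If $\eta$ is a fixed positive multiple of $\delta$ and $\Gamma$ has size $X\times Y$, then
\[
\EE e^{\eta Z(\Gamma)}\le\exp\bigl(C(\eta^2X+Y/\eta+1)\bigr).
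\]
\end{lemma}

\begin{proof}
Divide $\Gamma$ into cells of size $\eta^{-2}\times\eta$, trimmed at the boundary.
A path has at most $P=\eta^2X+Y/\eta+1$ cells, and there are at most $2^P$ paths between opposite corners.
Let $U$ be the number of points in a block formed by $h$ cells of one row or column.
By~\eqref{eq:p}, we have $\EE U\le Chn^{1/3}/\eta$.
By Lemma~\ref{lem:indep}(b), $U$ is a difference of two sums, each of at most $h\eta^{-2}\ell$ independent indicators.
Hoeffding's lemma and the Cauchy--Schwarz inequality give $\EE\exp(2\eta n^{-1/3}U)\le e^{Ch}$.
Now use independence within each family of a path, apply Cauchy--Schwarz to the two families, and sum over the paths.
\end{proof}

Apply this with $\eta=\delta=\eps^{1/3}$ to the two halves of the ring.
Markov's inequality shows that for every horizontal strip $Q$ of height $\eps\le1$, whp
\begin{equation}
\label{eq:strip}
L_{2/3}(Q)\le C\eps^{1/3}n^{2/3}.
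\end{equation}

\begin{proof}[Proof of the upper bound in Proposition~\ref{prop:rect} for $\alpha=2/3$]
Constants may now depend on $Q$.
Let $\eps$ be a negative power of $8$.
We shall choose a large integer $K$, and then a small negative power of two $\delta$.
Cover $Q$ by $N$ rows and $N'$ columns of cells of size $\eps K\times K$.
Then $KN\asymp n^{1/3}$ and $N'\le CN/\eps$.
Every increasing subsequence lies in one of at most $2^{N+N'}$ paths, so it suffices to bound the sum of $Z$ over the two families of each path.

For the vertical family of a fixed path, independence and Lemma~\ref{lem:moment} with $\eta=\eps^{-1/3}$ give
\[
\EE\exp\Bigl(\eps^{-1/3}\sum Z\Bigr)\le\exp\bigl(CN(\eps^{1/3}K+1)\bigr).
\]
If $K$ is large in terms of $\eps$, a union bound shows that whp every vertical family contributes at most $C\eps^{2/3}KN$.

Next, take any set of at most $2\eps^3N$ blocks in the horizontal family of a fixed path.
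Their total width is at most $\eps KN'\le CKN$.
Lemma~\ref{lem:moment} with $\eta=\eps$ gives $\EE\exp(\eps\sum Z)\le\exp(C\eps^2KN)$.
There are at most $2^{2N+N'}$ choices of a path and such a set.
So for large $K$, whp each such set contributes at most $C\eps KN$.

Call a horizontal block \defn{long} if it has more than $N'/(\eps^3N)$ cells.
A path has at most $\eps^3N$ long blocks.
Call any other horizontal block \defn{bad} if $Z>\gamma_{2/3}v_{2/3}+\eps K$, where the value is computed with the label thresholds $jn/R$.
Under the coupling, $Z$ equals $\widehat L_{2/3}$ of the corresponding box unless some class contains a decreasing pair in that box.
By Corollary~\ref{cor:pair}, this exception has probability at most $C_{\eps,K}\delta^{3/2}+o(1)$.
The box lies in the deterministic box obtained by extending the thresholds by $n/R$ at each end.
By~\eqref{eq:boxLLN}, the probability that a given block is bad is thus at most a number $p$, which we can make arbitrarily small by taking $K$ large and then $\delta$ small.
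By independence, some path has $\eps^3N$ or more bad blocks with probability at most $2^{2N+N'}p^{\eps^3N}$.
This tends to $0$ for small $p$.

Hence whp the long and bad blocks of any path contribute at most $C\eps KN$.
By H\"older's inequality, the other horizontal blocks contribute at most
\[
\sum(\gamma_{2/3}v_{2/3}+\eps K)\le
n^{1/3}\bigl(\gamma_{2/3}(\chi_+W)^{2/3}\sigma^{1/3}+o(1)\bigr)+\eps KN .
\]
All the errors are $O(\eps^{2/3}n^{1/3})$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Tracing decreasing subsequences backwards}

Lemma~\ref{lem:indep} says nothing about decreasing paths.
Instead, we read each part of a decreasing subsequence in an earlier line of the MLQ.

\begin{proof}[Proof of the upper bound in Proposition~\ref{prop:rect} for $\alpha=1/3$]
Constants may again depend on $Q$.
Fix small $\delta,\eps>0$, and put $\zeta=\eps\delta$.
We shall choose $K$ large in terms of these.
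Let $m$ be the power of $2$ in $(\delta\ell/2,\delta\ell]$, and put $M=\lceil K\ell/m\rceil\le3K/\delta$.
Use Theorem~\ref{thm:AGS} with sizes $k_0<\dots<k_{NM}$ that are consecutive multiples of $m$ and cover the labels of $Q$, with $N$ minimal.
Then $KN\asymp n^{1/3}$.
A step within one class has order less than $m$.
By Theorem~\ref{thm:steps}(b), at a cost of $C\delta^{1/2}n^{1/3}$ terms, we may restrict attention to subsequences whose classes strictly decrease.

For $1\le i\le N$, let \defn{row} $i$ be the MLQ formed by the lines $q_{(i-1)M},\dots,q_{iM}$.
It determines the sites of the classes in $((i-1)M,iM]$ in line $iM$, and we say that these classes belong to row $i$.
Rows whose indices have the same parity are independent.
Thus, if $E_i$ is an event determined by row $i$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:parity}
\PP\Bigl(\bigcap_iE_i\Bigr)\le\prod_i\PP(E_i)^{1/2}.
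\end{equation}

Consider a subsequence whose last term belongs to row $i_0$.
That row contains at most $M$ terms, so we need only count the terms in rows $i>i_0$.
For $i\ge i_0$, let $u_i$ be the position in line $iM$ of the first term of class at most $iM$.
For $i>i_0$, let $d_i$ be the distance that the first term of class at most $(i-1)M$ moves between lines $(i-1)M$ and $iM$.
By Lemma~\ref{lem:order}(a), we have $u_i\le u_{i-1}+d_i$, and the terms of row $i$ stand in line $iM$, in their original order, within $[u_i,u_{i-1}+d_i)$.

Divide $\ZZ$ into cells of length $g=\eps K\ell$.
Let $N'\le CN/\eps$ be the number of cells that meet the sites of $Q$.
Put
\[
U_i=\lfloor u_i/g\rfloor,\qquad e_i=\lfloor d_i/g\rfloor,\qquad t_i=U_{i-1}-U_i+e_i+2\ge1,\qquad E=\sum_{i>i_0}e_i .
\]
The terms of row $i$ then lie in the $t_i$ cells starting with cell $U_i$.
The position $u_N$ is a site of $Q$, and $u_{i_0}$ is weakly to the left of a site of $Q$.
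Telescoping gives
\begin{equation}
\label{eq:telescope}
\sum_{i>i_0}t_i\le N'+E+2N .
\end{equation}
Call $(i_0,U_N,(t_i,e_i)_{i>i_0})$ the \defn{profile} of the subsequence.
It determines all the $U_i$.
By~\eqref{eq:telescope}, there are at most $e^{C(N/\eps+E)}$ profiles with a given $E$.

Fix a profile.
If $e_i\ge1$, then a customer in the first line of row $i$ starts in cell $U_{i-1}$ and moves at least $e_ig$ within that row.
By Lemma~\ref{lem:delay} with $\Delta=m/n$, this implies an event determined by row $i$ of probability at most $Ce^{-c\delta^2\eps Ke_i}$.
By~\eqref{eq:parity}, the profile occurs with probability at most $p^E$, where $p\to0$ as $K\to\infty$.
Summing over profiles, we find that for large $K$, whp every subsequence has $E\le\zeta N$.
For such a profile, the inequalities $U_{i-1}\ge U_i-e_i-1$ show that all the cells involved are within $(E+N+2)g=O(\eps n)$ of the sites of $Q$.

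Let $\Gamma_i$ be the box formed by the $t_i$ cells starting with cell $U_i$ and by the labels $(k_{(i-1)M},k_{iM}]$.
Call row $i$ \defn{long} if $t_i>(N'+3N)/(\zeta N)$.
This threshold is bounded in terms of $\eps$ and $\delta$, and there are at most $\zeta N$ long rows by~\eqref{eq:telescope}.
Call any other row \defn{bad} if, in these cells of its last line, its classes contain a strictly decreasing sequence of length greater than $\gamma_{1/3}v_{1/3}(\Gamma_i)+\eps K$.
Apply Theorem~\ref{thm:AGS} to the row alone.
Then~\eqref{eq:boxLLN} shows that it is bad with probability at most $p'$ for large $n$, where $p'\to0$ as $K\to\infty$.
By~\eqref{eq:parity}, the probability that some profile with $E\le\zeta N$ has $\zeta N$ or more bad rows is at most $e^{CN/\eps}2^N(p')^{\zeta N/2}$.
This tends to $0$ for large $K$.

Each row contains at most $M$ terms.
So whp the long and bad rows contribute at most $2\zeta NM\le6\eps KN$.
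By~\eqref{eq:telescope}, the total width of the boxes $\Gamma_i$ is at most $Wn+O(\eps n)$.
By H\"older's inequality and the continuity of $\chi$, the other rows contribute at most
\[
\sum\bigl(\gamma_{1/3}v_{1/3}(\Gamma_i)+\eps K\bigr)\le
n^{1/3}\bigl(\gamma_{1/3}(\chi_+W)^{1/3}\sigma^{2/3}+\omega(\eps)+o(1)\bigr),
\]
where $\omega(\eps)\to0$ as $\eps\to0$.
Letting $\eps$ and $\delta$ tend to $0$ completes the proof.
\end{proof}

\subsection{From rectangles to curves}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, divide an admissible curve into short segments.
Horizontal and vertical segments contribute nothing to the integral.
Apply Proposition~\ref{prop:rect} to the rectangles spanned by the other segments, and concatenate the subsequences.
The resulting bound is a Riemann sum for $\gamma_\alpha$ times the integral along the curve.

For the upper bound, discard the points with $y<\eps$ or $y>1-\eps$.
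By Theorem~\ref{thm:steps}(a) and~\eqref{eq:strip}, this costs at most $C\eps^{1/3}n^\alpha$ whp.
The coordinate $s=s(y)$ is now bounded.
Fix a small $\zeta>0$.
Join the points of a monotone subsequence by a polygon in the $(\xi,s)$-plane, and cut it into $O_\eps(1/\zeta)$ pieces, each of extent at most $\zeta$ in both coordinates.
Enlarge the rectangle spanned by each piece to one with corners in a fixed grid of mesh $\eta$.
Only finitely many rectangles arise, so whp Proposition~\ref{prop:rect} holds for all of them at once.
Up to an error that tends to $0$ with $\eta$, the length of the subsequence divided by $n^\alpha$ is then at most
\[
\gamma_\alpha\sum(\chi_+\,\Delta\xi)^\alpha|\Delta s|^{1-\alpha},
\]
where the sum is over the pieces.
The sum $\sum(\Delta\xi)^\alpha|\Delta s|^{1-\alpha}$ is bounded by H\"older's inequality, and $\chi^\alpha$ is uniformly continuous.
So as $\zeta\to0$, the displayed expression differs by $o(1)$ from $\gamma_\alpha$ times the integral along the polygon through the cut points.
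That integral is at most $V_\alpha(Q)$.
Letting $\eta$, $\zeta$, and $\eps$ tend to $0$ in this order gives the upper bound.

Finally, $L_{2/3}L_{1/3}\ge n$ by the Erd\H os--Szekeres theorem.
Since both constants $\gamma_\alpha$ are finite, both are positive.
\end{proof}

%=====================================================================
\section{Final remarks}
\label{sec:remarks}

The exponents can be read off from Lemma~\ref{lem:local}.
A box of side $n^{2/3}$ holds about $n^{1/3}$ points, but its longest decreasing subsequence has tight length.
Its points therefore fall into a tight number of increasing runs, which are the counterparts on the ring of the convoys of~\cite{AAV}.
A monotone curve crosses about $n^{1/3}$ such boxes.
In each box, an increasing subsequence can collect a positive fraction of the points, while a decreasing subsequence takes at most one point from each run.

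Applying the Erd\H os--Szekeres theorem to a thin horizontal strip in~\eqref{eq:V} gives
\[
\gamma_{2/3}\,\gamma_{1/3}\ge1 .
\]
We do not know the value of either constant, or the order of the fluctuations of $L_\alpha$.

It would be interesting to treat the partially asymmetric process.
Its multiline queues allow a customer to pass a free site~\cite{Martin}, so Lemma~\ref{lem:order} fails, and our proof does not apply as it stands.

\end{document}
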